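\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\title{The size of the gap in the List Square Coloring Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The square $G^2$ of a graph $G$ is obtained by joining all pairs of vertices at distance at most $2$. Write $\chi$ for the chromatic number and $\chi_\ell$ for the list chromatic number. Kim and Park disproved the List Square Coloring Conjecture by showing that $\chi_\ell(G^2)-\chi(G^2)$ is unbounded, and Noel then asked whether $\chi_\ell(G^2)=o(k^2)$, where $k=\chi(G^2)$. We answer this question by proving $\chi_\ell(G^2)\le 30k^{3/2}\sqrt{\ln k}$ for $k\ge2$. More generally, every $k$-colorable graph of maximum degree $\Delta\ge2$ has list chromatic number at most $21\sqrt{k\Delta\ln\Delta}$. For bipartite graphs the best previous bound had order $\Delta/\ln\Delta$. We also strengthen the theorem of Kim and Park from below: the gap can be $(1-o(1))k\ln k$ for bipartite graphs $G$ of arbitrarily large girth.
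\end{abstract}

\section{Introduction}

All graphs are finite and simple. We write $\Delta(H)$ for the maximum degree of a graph $H$, $\chi(H)$ for its chromatic number, and $[n]$ for $\{1,\ldots,n\}$. A \emph{list assignment} $L$ gives each vertex $v$ a finite set $L(v)$ of colors. The graph $H$ is \emph{$L$-colorable} if it has a proper coloring in which every $v$ gets a color from $L(v)$. The \emph{list chromatic number} $\chi_\ell(H)$ is the least $q$ such that $H$ is $L$-colorable whenever all lists have size at least $q$. In the \emph{$r$th power} $G^r$ of a graph $G$, two distinct vertices of $G$ are adjacent when their distance in $G$ is at most $r$.

The following conjecture is due to Kostochka and Woodall \cite{KW}.

\begin{conjecture}\label{LSCC}
{\rm\bf (List Square Coloring Conjecture)} Every graph $G$ satisfies $\chi_\ell(G^2)=\chi(G^2)$.
\end{conjecture}

Kim and Park \cite{KP} refuted it. For every odd prime $n$ they found a graph whose square is complete multipartite with $2n-1$ parts of size $n$, and they deduced that $\chi_\ell(G^2)-\chi(G^2)\ge n-1$. They later gave bipartite counterexamples \cite{KPbip}. Hasanvand \cite{Has} found cubic bipartite ones, some planar and some of girth $6$, and Noel \cite{NoelTotal} recently showed that equality can fail even for total graphs.

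It remains to decide how large the gap can be. Following Kosar, Petrickova, Reiniger and Yeager \cite{KPRY}, let
\[ f_r(k)=\max\{\chi_\ell(G^r):\chi(G^r)=k\}. \]
By a theorem of Alon \cite{Alon} on complete multipartite graphs, the squares in \cite{KP} have list chromatic number of order $k\ln k$. Examples of this order for all powers are given in \cite{KPRY}. In the other direction, Kwon observed that greedy coloring gives $f_2(k)<k^2$ (see \cite{Noel}). This was extended in \cite{KPRY} to $f_r(k)<k^2$ for even $r$ and $f_r(k)<k^3$ for odd $r\ge3$. Noel \cite{Noel} asked whether the greedy bound has the wrong order of magnitude (see also \cite[Question 1]{KKP}).

\begin{question}\label{NoelQ}
Is $f_2(k)=o(k^2)$?
\end{question}

A closely related problem is to use a small chromatic number to improve greedy list coloring of graphs of maximum degree $\Delta$. Alon and Krivelevich \cite{AK} conjectured that lists of size $O(\ln\Delta)$ suffice for bipartite graphs. Yu and Yu \cite{YY} recently disproved this with a lower bound of order $(\ln\Delta)^2/(\ln\ln\Delta)^3$. The known upper bounds have order $\Delta/\ln\Delta$; see Bradshaw, Mohar and Stacho \cite{BMS} and the discussion in \cite{YY}.

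\medskip
In this paper we answer Question~\ref{NoelQ} affirmatively, with a saving in the exponent. We prove (Theorem~\ref{general}) that every graph $H$ of maximum degree $\Delta\ge2$ satisfies
\[ \chi_\ell(H)\le 21\sqrt{\chi(H)\,\Delta\ln\Delta}. \]
For bipartite graphs this is $O(\sqrt{\Delta\ln\Delta})$. For squares it gives (Theorem~\ref{powers})
\[ f_2(k)\le 30\,k^{3/2}\sqrt{\ln k}\qquad(k\ge2). \]
The same bound holds for all even powers, and for odd powers $k^3$ is replaced by $37k^2\sqrt{\ln k}$.

We also show that a large gap does not require short cycles or odd cycles. For every large $k$ there are bipartite graphs $G$ of arbitrarily large girth with $\chi(G^2)=\Delta(G)+1=k$ and $\chi_\ell(G^2)\ge(1-o(1))k\ln k$ (Theorem~\ref{girth}). We know of no earlier counterexamples to Conjecture~\ref{LSCC} of arbitrarily large girth. These graphs match, but do not improve, the known order $k\ln k$ of the lower bound on $f_2(k)$.

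\medskip
Section~\ref{sec:upper} proves the upper bounds through a sequence of lemmas, and Section~\ref{sec:construction} constructs the graphs of large girth.

\section{Upper bound}\label{sec:upper}

Until the end of the proof of Theorem~\ref{general}, fix integers $k,\Delta\ge2$, a graph $H=(V,E)$ with $\Delta(H)\le\Delta$, and a partition of $V$ into independent sets $V_1,\ldots,V_k$. Let $D>0$ be a real number, to be chosen later. A set $I\subseteq V$ is \emph{$D$-degenerate} if it has a linear order in which every vertex is preceded by at most $D$ of its neighbors in $I$.

As in the kernel method (see Galvin \cite{Galvin}), we treat the colors one at a time. Each color is reserved for a $D$-degenerate set of vertices, and the remaining conflicts are resolved at random at the end. To ensure that every vertex has many colors reserved for it, we give each vertex $v$ a credit $z_v$. The credit rises when $v$ is selected and falls when $v$ is passed over, and we keep a quadratic form in the credits positive semidefinite.

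For $z,y\in\mathbb{R}^V$, let
\[ Q_z(y)=\sum_{v\in V}z_vy_v^2-2\sum_{uv\in E}y_uy_v. \]
We call $z$ \emph{admissible} if $Q_z(y)\ge0$ for all $y\in\mathbb{R}^V$. Part (3) of the first lemma is the standard ground state representation of such a form.

\begin{lemma}\label{ground}
The following statements hold.
\begin{itemize}
\item[\rm(1)] The vector with all entries equal to $\Delta$ is admissible.
\item[\rm(2)] If $z$ is admissible, then $z_v\ge0$ for every $v\in V$.
\item[\rm(3)] If $z$ is admissible, then there are positive numbers $x_v$, $v\in V$, such that
\begin{equation}\label{eq:ground}
Q_z(y)\ge\sum_{uv\in E}x_ux_v\left(\frac{y_u}{x_u}-\frac{y_v}{x_v}\right)^2\quad\mbox{for all }y\in\mathbb{R}^V.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Statement (1) follows from $2y_uy_v\le y_u^2+y_v^2$. For (2), let $y$ be the indicator vector of $v$.

For (3), we may treat the components separately and assume that $H$ is connected. Let $M$ be the symmetric matrix of $Q_z$, so that $M_{vv}=z_v$ and $M_{uv}=-1$ for $uv\in E$. For large $t$, the matrix $t\,\mathrm{Id}-M$ is nonnegative and irreducible. By the Perron--Frobenius theorem, $M$ has an eigenvector $x$ with positive entries. Its eigenvalue is nonnegative because $z$ is admissible. Hence $z_v\ge\sum_{u\in N(v)}x_u/x_v$ for every $v$, and
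\[ Q_z(y)\ge\sum_{uv\in E}\left(\frac{x_v}{x_u}y_u^2+\frac{x_u}{x_v}y_v^2-2y_uy_v\right). \]
This is (\ref{eq:ground}).
\end{proof}

Given positive numbers $x_v$ and disjoint sets $S,T\subseteq V$, put
\[ w(S)=\sum_{v\in S}x_v^2,\qquad
\mu(S)=\sum_{\substack{uv\in E\\ u,v\in S}}x_ux_v,\qquad
\mu(S,T)=\sum_{\substack{uv\in E\\ v\in S,\ u\in T}}x_ux_v. \]
The next lemma is the only one that uses the $k$-coloring of $H$.

\begin{lemma}\label{exchange}
For all positive numbers $x_v$ and every $P\subseteq V$, there is a $D$-degenerate set $I\subseteq P$ such that
\begin{equation}\label{eq:exchange}
D\,w(S)\le kD\,w(T)+\mu(S,I\setminus T)
\end{equation}
for all $S\subseteq P\setminus I$ and all $T\subseteq I$.
\end{lemma}

\begin{proof}
Choose $I\subseteq P$ to maximize $F(I)=D\,w(I)-\mu(I)$. For every $v\in I$,
\[ 0\le F(I)-F(I\setminus\{v\})=x_v\Big(Dx_v-\sum_{u\in N(v)\cap I}x_u\Big). \]
Thus $v$ has at most $D$ neighbors $u\in I$ with $x_u\ge x_v$. Ordering $I$ by nonincreasing value of $x$ shows that $I$ is $D$-degenerate.

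Let $S\subseteq P\setminus I$ and $T\subseteq I$. For $i\in[k]$, put $S_i=S\cap V_i$ and $J_i=(I\setminus T)\cup S_i$. As $S_i$ is independent, $\mu(J_i)\le\mu(I)+\mu(S_i,I\setminus T)$. Therefore
\[ 0\ge F(J_i)-F(I)\ge D\,w(S_i)-D\,w(T)-\mu(S_i,I\setminus T). \]
Summing over $i\in[k]$ gives (\ref{eq:exchange}).
\end{proof}

We now turn (\ref{eq:exchange}) into an inequality between quadratic forms by integrating over level sets, a device familiar from proofs of Cheeger's inequality. Let $\mathbf{1}_S$ denote the indicator vector of $S$.

\begin{lemma}\label{step}
For every admissible $z$ and every $P\subseteq V$, there is a $D$-degenerate set $I\subseteq P$ such that
\[ z'=z+kD\,\mathbf{1}_I-\frac D2\,\mathbf{1}_{P\setminus I} \]
is admissible.
\end{lemma}

\begin{proof}
Take $x$ from (3) of Lemma~\ref{ground}, and then take $I$ from Lemma~\ref{exchange}. Let $y\in\mathbb{R}^V$ be arbitrary and put $\psi_v=y_v/x_v$. For $t>0$, define
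\[ S_t=\{v\in P\setminus I:\psi_v^2>t\},\qquad T_t=\{u\in I:2\psi_u^2>t\}. \]
Then
\[ \int_0^\infty w(S_t)\,dt=\sum_{v\in P\setminus I}y_v^2,\qquad
\int_0^\infty w(T_t)\,dt=2\sum_{u\in I}y_u^2. \]
An edge $uv$ with $u\in I$ and $v\in P\setminus I$ contributes to $\mu(S_t,I\setminus T_t)$ exactly when $2\psi_u^2\le t<\psi_v^2$. The set of such $t$ has length at most $2(\psi_u-\psi_v)^2$, since
\[ 2(\psi_u-\psi_v)^2-(\psi_v^2-2\psi_u^2)=(2\psi_u-\psi_v)^2\ge0. \]
So by (\ref{eq:ground}),
\[ \int_0^\infty\mu(S_t,I\setminus T_t)\,dt\le2\sum_{uv\in E}x_ux_v(\psi_u-\psi_v)^2\le2Q_z(y). \]
Applying (\ref{eq:exchange}) to $S_t$ and $T_t$ and integrating over $t$, we obtain
\[ D\sum_{v\in P\setminus I}y_v^2\le2kD\sum_{u\in I}y_u^2+2Q_z(y). \]
After division by $2$, this says that $Q_{z'}(y)\ge0$.
\end{proof}

The conclusion of Lemma~\ref{step} restores its hypothesis, so the lemma can be applied any number of times, with a new vector $x$ each time. The initial credit $\Delta$ is needed only once, however many colors there are.

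\begin{lemma}\label{cover}
For every list assignment $L$ of $H$, there are $D$-degenerate sets $I_c\subseteq\{v:c\in L(v)\}$, one for each color $c$, such that every vertex $v$ belongs to $I_c$ for at least
\[ \frac{|L(v)|-2\Delta/D}{2k+1} \]
colors $c$.
\end{lemma}

\begin{proof}
Start from the admissible vector with all entries equal to $\Delta$. For each color $c$ in turn, apply Lemma~\ref{step} to the current vector $z$ and to $P=\{v:c\in L(v)\}$. Call the resulting set $I_c$, and replace $z$ by $z'$. The final vector is admissible. If $v\in I_c$ for exactly $m$ colors $c$, then (2) of Lemma~\ref{ground} gives
\[ 0\le\Delta+kDm-\frac D2\big(|L(v)|-m\big). \]
Equivalently, $(2k+1)m\ge|L(v)|-2\Delta/D$.
\end{proof}

The last step is a routine use of the Lov\'asz Local Lemma, in the spirit of Reed \cite{Reed}. We use the following form (see \cite{AS}). Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $d$ of the others. If $ep(d+1)\le1$, then with positive probability none of the events occurs.

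\begin{lemma}\label{round}
Let $L$ be a list assignment of $H$, and let $I_c\subseteq\{v:c\in L(v)\}$ be $D$-degenerate for each color $c$. If every vertex belongs to $I_c$ for at least $4e(D+1)\ln\Delta$ colors $c$, then $H$ is $L$-colorable.
\end{lemma}

\begin{proof}
For each $c$, fix an order showing that $I_c$ is $D$-degenerate. Mark each pair $(v,c)$ with $v\in I_c$ independently with probability $1/(D+1)$. Say that $v$ \emph{wins} $c$ if $(v,c)$ is marked and $(u,c)$ is unmarked for every neighbor $u$ that precedes $v$ in $I_c$. Adjacent vertices never win the same color, so it suffices to find an outcome in which every vertex wins a color.

If $v\in I_c$, then $v$ wins $c$ with probability at least
\[ \frac1{D+1}\left(1-\frac1{D+1}\right)^D\ge\frac1{e(D+1)}. \]
For fixed $v$, these events are independent for different colors. Hence the event that $v$ wins no color has probability at most $\exp(-4\ln\Delta)=\Delta^{-4}$. This event is determined by the marks at $v$ and its neighbors. It is therefore mutually independent of the corresponding events for the vertices at distance more than $2$ from $v$, and at most $\Delta^2$ other vertices lie within distance $2$. Since $e(\Delta^2+1)\le\Delta^4$ for $\Delta\ge2$, the Local Lemma applies.
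\end{proof}

Lemmas~\ref{cover} and~\ref{round} together give our general bound.

\begin{theorem}\label{general}
Let $k,\Delta\ge2$ be integers. If $H$ is $k$-colorable and $\Delta(H)\le\Delta$, then
\[ \chi_\ell(H)\le21\sqrt{k\Delta\ln\Delta}. \]
\end{theorem}

\begin{proof}
Put $b=4e(2k+1)\ln\Delta$ and $D=\sqrt{2\Delta/b}$. By Lemmas~\ref{cover} and~\ref{round}, $H$ is $L$-colorable whenever all lists have size at least
\[ \frac{2\Delta}{D}+b(D+1)=b+\sqrt{8\Delta b}. \]
If $b\le\Delta$, it follows that
\[ \chi_\ell(H)\le(1+\sqrt8)\sqrt{\Delta b}+1. \]
If $b>\Delta$, the same inequality follows from the greedy bound $\chi_\ell(H)\le\Delta+1$. Since $\Delta b\ge40e\ln2>64$, the right side is at most $4\sqrt{\Delta b}$. Finally, $b\le10ek\ln\Delta$ and $4\sqrt{10e}<21$.
\end{proof}

The case $r=2$ of the following main theorem answers Question~\ref{NoelQ}.

\begin{theorem}\label{powers}
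Let $r\ge2$, and let $G$ be a graph with $\chi(G^r)=k\ge2$. Then
\[ \chi_\ell(G^r)\le
\begin{cases}
30\,k^{3/2}\sqrt{\ln k}&\mbox{if $r$ is even,}\\
37\,k^{2}\sqrt{\ln k}&\mbox{if $r$ is odd.}
\end{cases} \]
\end{theorem}

\begin{proof}
Let $\rho=\lfloor r/2\rfloor$. A ball of radius $\rho$ in $G$ is a clique of $G^r$, so it has at most $k$ vertices. Hence a ball of radius $j\rho$ has at most $k^j$ vertices. If $r$ is even, then $r=2\rho$ and $\Delta(G^r)\le k^2$. If $r$ is odd, then $r\le3\rho$ and $\Delta(G^r)\le k^3$. Now apply Theorem~\ref{general}, noting that $21\sqrt2<30$ and $21\sqrt3<37$.
\end{proof}

\section{Construction}\label{sec:construction}

We turn to counterexamples of large girth. In place of the Latin squares of \cite{KP} we use a random lift, in the sense of Amit and Linial \cite{AL}, and we remove its short cycles by the deletion method of Erd\H{o}s (see \cite{AS}). The final count adapts the usual argument for complete multipartite graphs \cite{Alon}.

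Fix an integer $g\ge3$, and let $k$ be larger than a suitable absolute constant. Put
\[ t=\lceil(\ln k)^2\rceil,\qquad N=kt,\qquad s=\ln k-6\ln\ln k,\qquad q=\lfloor(k-1)s\rfloor. \]
Let $n$ be a multiple of $\binom Nq$ that is sufficiently large in terms of $k$ and $g$, and put $m=\lceil5n(\ln k)/k\rceil$.

\begin{construction}\label{construction}\rm
Take disjoint sets $A_1,\ldots,A_k,B_1,\ldots,B_k$ of $n$ vertices each. For each ordered pair $(i,j)$ with $i\ne j$, join $A_i$ to $B_j$ by a uniformly random perfect matching, independently of the other pairs. Call the resulting bipartite graph $G_0$, and let $A=A_1\cup\cdots\cup A_k$.
\end{construction}

The graph $G_0$ is $(k-1)$-regular. Each set $A_i\cup B_i$ contains no edge, and no vertex has two neighbors in it. Hence these $k$ sets form a proper coloring of $G_0^2$. We show next that every independent set of $G_0^2$ inside $A$ lies almost entirely in one of them.

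\begin{lemma}\label{random}
With positive probability, $G_0$ has both of the following properties.
\begin{itemize}
\item[\rm(1)] If $X\subseteq A$ is independent in $G_0^2$, then $|X\setminus A_i|<2m$ for some $i\in[k]$.
\item[\rm(2)] There are at most $n$ cycles of length less than $g$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $X\subseteq A$ and put $a_i=|X\cap A_i|$. For a given $j$, the neighborhoods in $B_j$ of the sets $X\cap A_i$, $i\ne j$, are independent uniformly random sets of sizes $a_i$. If $X$ is independent in $G_0^2$, they are pairwise disjoint. A random $a$-subset of $B_j$ misses a given set of size $a'$ with probability at most $\exp(-aa'/n)$. Expose the neighborhoods one at a time, for all $j$. Each pair $\{i,i'\}$ occurs for $k-2$ values of $j$, so
\begin{equation}\label{eq:indep}
\Pr(X\mbox{ is independent in }G_0^2)\le\exp\Big(-\frac{k-2}{n}\sum_{i<i'}a_ia_{i'}\Big).
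\end{equation}

Call a pair $(Y,Y')$ of $m$-subsets of $A$ \emph{bad} if no $A_i$ meets both sets and $Y\cup Y'$ is independent in $G_0^2$. When no $A_i$ meets both sets, the sum in (\ref{eq:indep}) for $X=Y\cup Y'$ is at least $m^2$. Also $\binom{kn}{m}\le(ekn/m)^m\le k^{2m}$. So the expected number of bad pairs is at most
\[ k^{4m}\exp\Big(-\frac{(k-2)m^2}{n}\Big)\le k^{-(1-10/k)m}, \]
which tends to $0$ as $n\to\infty$.

Suppose that $X$ violates (1), and let $a=\max_i|X\cap A_i|$, so that $|X|\ge a+2m$. Distribute the sets $X\cap A_i$ between two groups, always adding the next set to a group with the fewest vertices so far. The final sizes of the groups differ by at most $a$, so each has at least $m$ vertices. Thus $X$ contains a bad pair. It follows that (1) holds with probability tending to $1$.

There are at most $(2kn)^j$ possible cycles of length $j$, and each is present with probability at most $(n-j)^{-j}$. The expected number of cycles of length less than $g$ is therefore bounded as $n\to\infty$. By Markov's inequality, (2) also holds with probability tending to $1$.
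\end{proof}

Fix $G_0$ as in Lemma~\ref{random}. Choose a vertex of $A$ on each cycle of length less than $g$, and let $G$ be obtained by deleting the chosen vertices, of which there are at most $n$. Since all vertices of $B_1\cup\cdots\cup B_k$ remain, two vertices of $A\cap V(G)$ are adjacent in $G^2$ exactly when they are adjacent in $G_0^2$.

\begin{lemma}\label{lists}
The graph $G$ satisfies $\chi_\ell(G^2)>q$.
\end{lemma}

\begin{proof}
In each $A_i$, assign every $q$-subset of $[N]$ as a list to exactly $n/\binom Nq$ vertices. Give the vertices outside $A$ arbitrary lists of size $q$. Suppose that $G^2$ has a proper coloring from these lists.

By (1) of Lemma~\ref{random}, for each $c\in[N]$ we can choose $i(c)$ so that fewer than $2m$ vertices of $A\setminus A_{i(c)}$ have color $c$. Let $C_i=\{c\in[N]:i(c)=i\}$. Call a vertex of $A_i\cap V(G)$ \emph{exceptional} if its color is not in $C_i$. The total number of exceptional vertices is at most
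\begin{equation}\label{eq:few}
2mN\le11\,nt\ln k.
\end{equation}

The sets $C_i$ partition $[N]$, so at least $k-N/(t+1)=k/(t+1)$ indices $i$ satisfy $|C_i|\le t$. For such an $i$, the proportion of vertices of $A_i$ whose lists avoid $C_i$ is at least
\[ \frac{\binom{N-t}{q}}{\binom Nq}=\prod_{j=0}^{t-1}\Big(1-\frac q{N-j}\Big)\ge\Big(1-\frac st\Big)^t\ge e^{-s-s^2/t}\ge e^{-s-1}=\frac{(\ln k)^6}{ek}. \]
Here we used $N-t=(k-1)t$, $s^2\le t$, and $\ln(1-u)\ge-u-u^2$ for $0\le u\le1/2$. Every such vertex was either deleted or is exceptional. Comparing with (\ref{eq:few}) and dividing by $n$, we get
\[ \frac{(\ln k)^6}{e(t+1)}-1\le11\,t\ln k. \]
The left side has order $(\ln k)^4$ and the right side has order $(\ln k)^3$. This is a contradiction for large $k$.
\end{proof}

\begin{theorem}\label{girth}
There is a constant $k_0$ such that for all integers $k\ge k_0$ and $g\ge3$, some bipartite graph $G$ of girth at least $g$ satisfies $\chi(G^2)=\Delta(G)+1=k$ and
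\[ \chi_\ell(G^2)>(k-1)(\ln k-6\ln\ln k). \]
\end{theorem}

\begin{proof}
The graph $G$ above is bipartite and has girth at least $g$. Every remaining vertex of $A$ has degree $k-1$, so $k=\Delta(G)+1\le\chi(G^2)\le\chi(G_0^2)\le k$. Lemma~\ref{lists} gives $\chi_\ell(G^2)\ge q+1>(k-1)s$.
\end{proof}

\begin{remark}\rm
By Theorems~\ref{powers} and~\ref{girth}, the largest value of $\chi_\ell(G^2)-\chi(G^2)$ over graphs with $\chi(G^2)=k$ satisfies
\[ (1-o(1))\,k\ln k\le f_2(k)-k\le30\,k^{3/2}\sqrt{\ln k}. \]
Noel \cite{Noel} also asked whether $f_2(k)=O(k\ln k)$. We have not settled this stronger question.
\end{remark}

\end{document}
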